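# Automaticity of lattices acting on the hyperbolic plane times a tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which cocompact lattices in $PSL_2(\mathbb R)\times\mathrm{Aut}(T)$, for $T$ a regular tree, are automatic. As an application we show that the hierarchically hyperbolic group of Hughes and Valiunas is not automatic.

**AMS Classification.** 20F65; 20F10, 20F67, 22E40

Lattices acting on the product of the hyperbolic plane and a tree are easy to write down, as graphs of Fuchsian groups, and they are nonpositively curved in most of the current senses. Yet they need not be linear, or even residually finite.

Hughes and Valiunas [9] used such a lattice to show that a hierarchically hyperbolic group can fail to be biautomatic. They asked whether their group is automatic [9, Question 1.1], and later proved that it is asynchronously automatic [10].

We answer this question for all lattices of this kind. Recall that a group is *automatic* if its elements are represented by a regular language over a finite generating set, in such a way that words with adjacent endpoints stay uniformly close when read at the same speed. We call a lattice in $PSL_2(\mathbb R)\times\mathrm{Aut}(T)$ *irreducible* if its projection to $PSL_2(\mathbb R)$ is not discrete.

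**Theorem 1.** *Let $T$ be a regular tree of finite valence at least $3$. Then no irreducible cocompact lattice in $PSL_2(\mathbb R)\times\mathrm{Aut}(T)$ is automatic.*

The proof compares two ways of choosing a long word at random. Choosing it near a random flat shows that some part of the automaton carries wide families of parallel paths. Choosing it uniformly in that part gives a measure on geodesics whose two endpoints are independent. Irreducibility forces this measure to be a piece of the Liouville measure, for which the endpoints are never independent.

The converse of Theorem 1 and several special cases are given in Section 5.

## 1 Bands in an automaton

**The lattice.** Let $q+1$ be the valence of $T$ and let $\mathbb H$ be the hyperbolic plane. Put $X=\mathbb H\times T$, with its CAT(0) metric, and $G=PSL_2(\mathbb R)\times\mathrm{Aut}(T)$. Until the end of Section 4 we suppose that $\Gamma<G$ is an irreducible cocompact lattice which is automatic.

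The stabilizer in $\Gamma$ of a point of $T$ acts properly and cocompactly on $\mathbb H$. So by the Borel density theorem, $\Gamma$ and its subgroups of finite index have dense projections to $PSL_2(\mathbb R)$.

Fix $o=(o_1,o_2)\in X$ with $o_2$ a vertex, and put
$$\|g\|=d(o_1,go_1)+d(o_2,go_2)\log q .$$
This function is subadditive, and the volume growth of $X$ gives
$$\sum_{g\in\Gamma}e^{-\beta\|g\|}<\infty\qquad\text{for all }\beta>1. \tag{1}$$

**The automaton.** By [6, Theorem 2.5.1] we may assume that each $g\in\Gamma$ has exactly one representative $w_g$. Let $M$ be a deterministic automaton for this language in which every state lies on an accepting path. Paths are always directed, and we denote a path in $M$ and its value in $\Gamma$ by the same letter.

Let $\widetilde M$ be the graph with vertices $(g,s)$, where $g\in\Gamma$ and $s$ is a state. It has an edge from $(g,s)$ to $(ge,s')$ for each edge $e$ of $M$ from $s$ to $s'$. The group $\Gamma$ acts freely on $\widetilde M$ with quotient $M$. The *position* of $(g,s)$ is $go\in X$, and distances between vertices are distances between positions. Two paths in $M$ with the same ends and the same value extend to accepted words with the same value. Hence:

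**(U)** *There is at most one path from one vertex of $\widetilde M$ to another.*

Let $p_g(j)\in\Gamma$ be the value of $w_g$ with its last $j$ letters removed; it is $1$ if $j\ge|w_g|$. Representatives of adjacent elements fellow travel, and their lengths differ by a bounded amount [6, Lemma 2.3.9]. So there is $K$ such that edges of $\widetilde M$ move the position by at most $K$, and
$$d(p_g(j)o,\,p_h(j)o)\le K\,(d(go,ho)+1)\qquad\text{for all }g,h,j. \tag{2}$$

**Components.** A *component* of $M$ is a maximal strongly connected subgraph with at least one edge. Let $v$ be a vertex of $\widetilde M$ over a component $C$. Denote by $\widetilde C_v$ the connected piece of the preimage of $C$ which contains $v$, and by $\Gamma_v$ its stabilizer. Then $\widetilde C_v\to C$ is a regular covering with deck group $\Gamma_v$, so $\Gamma_v$ is finitely generated. Since $C$ is strongly connected, $\Gamma_v$ is generated by those $h$ for which there is a path from $v$ to $hv$. By (U) it is infinite.

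The next lemma is a form of the growth gap argument of [4].

**Lemma 1.1.** *Let $z$ be a nonempty path in a component $C$. Then $\sum e^{-\|u\|}<\infty$, the sum being taken over the paths $u$ in $C$ which do not contain $z$.*

*Proof.* Otherwise the sum diverges for such paths with a fixed initial state $s$ and terminal state $s'$. Choose a path $y$ from $s'$ to $s$ containing $z$. There are a finite set $U$ of these paths and $\beta>1$ such that
$$\theta:=|y|^{-1}e^{-\beta\|y\|}\sum_{u\in U}e^{-\beta\|u\|}>1 .$$
In a path beginning with $uy$, where $u\in U$, the first occurrence of $z$ ends inside $y$. This leaves at most $|y|$ possibilities for $u$. Thus a path can be written as $u_1y\cdots u_ky$, with $u_i\in U$, in at most $|y|^k$ ways. By (U), distinct paths from $s$ to $s$ have distinct values. So the sum in (1) is at least $\theta^k$ for every $k$, a contradiction. ∎

**Bands.** Let $\widetilde M^k$ be the graph whose vertices are $k$-tuples of vertices of $\widetilde M$ and whose edges are $k$-tuples of edges. A *band* is a finite strongly connected subgraph $B\subset\Gamma\backslash\widetilde M^k$ with at least one edge. Its *diameter* is the largest distance between two coordinates of a tuple representing one of its vertices.

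The $i$-th coordinate maps $B$ into a component $C_i$ of $M$. Call this coordinate *heavy* if $\sum e^{-\|u\|}=\infty$, the sum being taken over the paths $u$ in $C_i$ which are images of paths in $B$.

A finite strongly connected graph has a unique shift-invariant probability measure of maximal entropy on its bi-infinite paths, the *Parry measure*. It is a stationary ergodic Markov chain which gives positive probability to every edge. Its entropy is the logarithm of the spectral radius of the graph [15], [13].

**Lemma 1.2.** *Let $B$ be a band.*

(a) *If two coordinates are distinct at one vertex of $B$, they are distinct at all vertices.*

(b) *If the $i$-th coordinate is heavy, it maps the Parry measure of $B$ to that of $C_i$.*

(c) *If the $i$-th coordinate is heavy, the image of $\pi_1B$ has finite index in $\pi_1C_i$.*

*Proof.* (a) Suppose that two coordinates agree at some vertex. Lift to $\widetilde M^k$ a closed path which starts there and visits all vertices of $B$. In these two coordinates we get paths with the same ends, and they coincide by (U).

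(b) By Lemma 1.1 every path in $C_i$ is the image of a path in $B$. A path in $B$ is determined by its image and its two end vertices. Indeed, once a tuple over the initial vertex is chosen, these data determine the $i$-th coordinate of the terminal tuple, hence the whole terminal tuple, and (U) applies. So each path in $C_i$ has at least one and at most $|B|^2$ preimages, where $|B|$ is the number of vertices. The two graphs therefore have the same spectral radius, and the map preserves the entropy of invariant measures. The claim follows from the uniqueness of the Parry measure.

(c) By folding edges [16], factor the map as $B\to\bar B\to C_i$, where the first map is onto on edges and on fundamental groups and the second is an immersion. The graph $\bar B$ is strongly connected. Every path in $C_i$ lifts to it, so its spectral radius is at least the spectral radius $\rho$ of $C_i$.

Pull back to $\bar B$ a positive right eigenvector of the adjacency matrix of $C_i$. The resulting vector $r$ satisfies $A_{\bar B}\,r\le\rho r$, with strict inequality at each vertex where an outgoing edge fails to lift. By the Perron–Frobenius theorem, one strict inequality would make the spectral radius of $\bar B$ less than $\rho$. So all outgoing edges lift. The left eigenvector gives the same for incoming edges. Thus $\bar B\to C_i$ is a finite covering. ∎

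**Classes.** Two vertices of $\widetilde M$ are *parallel* if they are heavy coordinates of a tuple representing a vertex of a band. Consider the equivalence relation generated by parallelism and by lying in the same $\widetilde C_v$. We call its equivalence classes simply *classes*. They are permuted by $\Gamma$ with finitely many orbits.

If $v,v'$ are parallel through a band $B$, then by Lemma 1.2(c) the image of $\pi_1B$ in $\Gamma$ has finite index in both $\Gamma_v$ and $\Gamma_{v'}$. Since $\Gamma_{hv}=h\Gamma_vh^{-1}$, we obtain:

**Corollary 1.3.** *In a class with more than one element, the subgroups $\Gamma_v$ are pairwise commensurate, and the stabilizer of the class commensurates each of them.*

## 2 Flats and wide bands

**Flats.** Fix an isometric embedding $F_0:\mathbb R^2\to X$ which is a product of two geodesics, with $F_0(0)=o$. Let $\mathbf A\cong\mathbb R\times\mathbb Z$ be a subgroup of $G$, generated by translations along these geodesics, such that $aF_0(y)=F_0(y+a)$. For $x\in G$ we write $xF_0$ both for the translated embedding and for its image.

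Let $r_0$ be such that every point of $X$ is within $r_0$ of $\Gamma o$. Given $x$, choose for each $i\in\mathbb Z^2$ an element $g_i\in\Gamma$ with $d(g_io,xF_0(i))\le r_0$. Put $I_N=\{0,\dots,N-1\}^2$.

**Lemma 2.1.** *There are $D,\alpha>0$ with the following property. Let $Z(x,N)$ be the set of $z\in\Gamma$ such that $zo$ is within $D$ of $xF_0([-N,2N]^2)$. If $N$ is large compared with $n$, then for all $x$ and all $j\le n$ the set $\{p_{g_i}(j):i\in I_N\}$ contains at least $\alpha N^2$ elements of $Z(x,N)$.*

*Proof.* Put $f(i)=p_{g_i}(j)o$. Extend $f$ continuously to $\mathbb R^2$ by geodesic interpolation, first horizontally and then vertically. By (2) and the convexity of balls, $f$ maps the unit square with lower left corner $i$ into the ball of radius $r_1$ about $f(i)$. Here $r_1$ depends only on $K$ and $r_0$.

Let $\pi:X\to\mathbb R^2$ be the nearest point projection to $xF_0$. The map $\pi f$ moves points by at most $Kn+r_0+r_1+2$, which we may assume to be less than $N/4$. By Brouwer's theorem $\pi f([0,N]^2)$ contains $[N/4,3N/4]^2$, a set of area $N^2/4$.

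The projection of a ball of radius $r_1$ has area at most $4r_1^2$. This area tends to $0$ as the center moves away from the flat, because in $\mathbb H$ and in $T$ a ball far from a geodesic has a short projection to it. Choose $D$ so that the area is at most $1/8$ when the center is farther than $D$ from the flat. The balls about such points $f(i)$ account for area at most $N^2/8$. So there are at least $N^2/(32r_1^2)$ distinct points $f(i)$ within $D$ of the flat, and their projections lie in $[-N,2N]^2$. ∎

**Weights.** Normalize the Haar measure of the unimodular group $G$ so that $\Gamma\backslash G$ has mass $1$. For $u\in\Gamma$ let $\omega(u)$ be the measure of
$$\{x\in G:\ d(xo,o)\le D+2,\ \ d(uo,xF_0)\le D\},$$
and put $\omega(U)=\sum_{u\in U}\omega(u)$ for $U\subset\Gamma$.

**Lemma 2.2.**

(a) *There is $b$ such that $\omega(u)\le b\,e^{-\|u\|}$ for all $u$.*

(b) *If $H<\Gamma$ has infinite index and $f\in\Gamma$, then $\omega(\{u\in Hf:d(o,uo)\le r\})=o(r^2)$.*

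(c) *The number of pairs $(z,u)\in Z(x,N)\times U$ with $d(zuo,xF_0)\le D$ has mean at most $16N^2\omega(U)$ over $x\in\Gamma\backslash G$.*

*Proof.* (a) The set $\{x:d(xo,o)\le D+2\}$ is compact and is invariant under the stabilizer of $o$ in $G$. Averaging over this stabilizer, we may replace $uo$ by a uniformly random point in the product of a circle of radius $d(o_1,uo_1)$ and a sphere of radius $d(o_2,uo_2)$. The $D$-neighborhood of a geodesic passing within $D+2$ of the center meets such a circle in a set of bounded length, and such a sphere in a bounded number of vertices. This gives the estimate.

(b) Define functions with compact support on $H\backslash G$ by
$$\phi_1(x)=\#\{h\in H:d(ho,xo)\le D+2\},\qquad \phi_2(x)=\#\{u\in Hf:d(uo,xo)\le D+2\}.$$
Both are bounded. Let $\mathbf A_r=\mathbf A\cap[-r-2D-4,\,r+2D+4]^2$. If $d(o,uo)\le r$ and $x$ belongs to the set defining $\omega(u)$, then $d(uo,xao)\le D+2$ for a set of $a\in\mathbf A_r$ of measure at least $1$. So the weight in question is at most
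$$\int_{\mathbf A_r}\int_{H\backslash G}\phi_1(x)\,\phi_2(xa)\,dx\,da .$$
By the mean ergodic theorem this is $o(r^2)$, provided $L^2(H\backslash G)$ has no nonzero $\mathbf A$-invariant vector.

Let $\mathrm{Aut}(T)^+$ be the subgroup of index two preserving the bipartition of $T$. Both it and $PSL_2(\mathbb R)$ have the Howe–Moore property: in a unitary representation, a vector fixed by a noncompact closed subgroup is fixed by the whole group [14], [8]. So an $\mathbf A$-invariant vector is invariant under an open subgroup of index two in $G$. Such a vector is zero, because $H\backslash G$ has infinite measure.

(c) Each $z\in Z(x,N)$ satisfies $d(zo,xao)\le D+2$ for one of the $(3N+1)^2$ integer points $a\in[-N,2N]^2$. For fixed $a$ and $u$, the sum over $z$ unfolds the integral over $\Gamma\backslash G$ to an integral over $G$, whose value is $\omega(u)$. ∎

**Proposition 2.3.** *There are a class $V$ whose stabilizer has finite index in $\Gamma$, and constants $\delta,K_1>0$, with the following property. For arbitrarily large $R$, some band of diameter at most $K_1R$ has a vertex represented by a tuple in which at least $\delta R^2$ heavy coordinates are distinct elements of $V$.*

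*Proof.* Put $\delta=\alpha/2$ and $K_1=K(2r_0+3)$. Call a class *thin* if its stabilizer has infinite index. We choose $R,\ell,n,N$ and $x$ in this order.

Let $U_1$ be the set of $u\in\Gamma$ such that $d(o,uo)\le K_1R$ and, for some states $s,s'$, the vertices $(1,s)$ and $(u,s')$ lie in one thin class. For fixed $s,s'$ the second condition puts $u$ in one right coset of the stabilizer of that class. By Lemma 2.2(b), all large integers $R$ satisfy
$$16\,\omega(U_1)\le\delta R^2\cdot\alpha/16 .$$
Fix such an $R$.

Let $\mathcal B$ be the finite full subgraph of $\Gamma\backslash\widetilde M^{R^2}$ on the tuples of diameter at most $K_1R$. Its maximal strongly connected subgraphs containing an edge are bands; below we use only these. Let $U_2$ be the set of values of the images of paths of length at least $\ell$ in these bands, under coordinates which are not heavy. By Lemma 2.2(a) we can choose $\ell$ so that $16\,\omega(U_2)\le\alpha/16$.

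Choose $n\ge 8\ell|\mathcal B|/\alpha$, and let $N$ be a large multiple of $R$. Call $z\in Z(x,N)$ *exceptional* if $d(zuo,xF_0)\le D$ for at least $\delta R^2$ elements $u\in U_1$, or for at least one $u\in U_2$. By Lemma 2.2(c) we can choose $x$ with at most $\alpha N^2/8$ exceptional elements.

Cut $I_N$ into $R\times R$ tiles. Discard the tiles containing an index $i$ with $|w_{g_i}|<n$. The number of such indices is bounded independently of $x$ and $N$, so for large $N$ we lose at most $\alpha N^2/8$ indices.

For each remaining index $i$, lift the accepting path of $w_{g_i}$ to $\widetilde M$, starting over $1\in\Gamma$. Let $v_i(j)$ be its vertex $j$ steps before the end. The group coordinate of $v_i(j)$ is $p_{g_i}(j)$. By (2), as $j$ decreases from $n-1$ to $0$, the tuple of the $v_i(j)$ with $i$ in one tile follows a path in $\mathcal B$. The times $j$ split into at most $|\mathcal B|$ intervals. Each of them is a single time spent in none of our bands, or the whole time spent in one of them.

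For each $j<n$, Lemma 2.1 provides $\alpha N^2$ indices $i$ for which the $p_{g_i}(j)$ are distinct elements of $Z(x,N)$. Remove the discarded indices and those giving exceptional elements. At least $3\alpha N^2/4$ indices are left; call them *active* at time $j$.

Call an active index *bad* at time $j$ unless the tuple of its tile is then in a band in which this index is a heavy coordinate. Suppose that $i$ is bad at two times $j>j'$ of the same interval. If $j-j'\ge\ell$, then $p_{g_i}(j')\in p_{g_i}(j)U_2$, which makes $p_{g_i}(j)$ exceptional. So $j-j'<\ell$, and each index is bad at most $\ell|\mathcal B|$ times. Hence at some time $j$ at most $\ell|\mathcal B|N^2/n\le\alpha N^2/8$ indices are bad.

At this time some tile contains at least $\delta R^2$ active indices which are not bad. The corresponding $v_i(j)$ are distinct heavy coordinates of a band, so they lie in one class. This class is not thin, for otherwise the definition of $U_1$ would make each of these $p_{g_i}(j)$ exceptional.

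Finally, there are only finitely many orbits of classes. After translating by $\Gamma$, the same class occurs for arbitrarily large $R$. ∎

## 3 Random lines

From now on $V$ is the class given by Proposition 2.3 and $H$ is its stabilizer.

**Lemma 3.1.** *For $v\in V$ the group $\Gamma_v$ has no finite orbit in $\mathbb H\cup\partial\mathbb H$. Moreover, either all $\Gamma_v$ with $v\in V$ have bounded orbits in $T$, or all act cocompactly on $T$ with no finite orbit in $\partial T$.*

*Proof.* By Corollary 1.3, boundedness of the orbits in $T$ does not depend on $v$, and $H$ commensurates $\Gamma_v$.

Suppose that these orbits are unbounded. Being finitely generated, $\Gamma_v$ contains a hyperbolic automorphism of $T$ and acts cocompactly on a unique minimal subtree. This subtree depends only on the commensurability class of $\Gamma_v$. So it is invariant under the cocompact group $H$, and therefore equals $T$.

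The ends with a finite $\Gamma_v$-orbit form an $H$-invariant set of at most two points. If it were nonempty, a subgroup of finite index in $H$ would be a lattice in $PSL_2(\mathbb R)\times\mathrm{Aut}(T)_\eta$ for some end $\eta$. That group is not unimodular, so the set is empty.

Next we show that the projection of $\Gamma_v$ to $PSL_2(\mathbb R)$ is infinite. Otherwise $\Gamma_v$, which is infinite and acts properly on $X$, has unbounded orbits in $T$, and so acts cocompactly on $T$. Then $\Gamma$ is a finite union of double cosets $\Gamma_vfS$, where $S$ is the stabilizer of $o_2$. The projection of $\Gamma$ is thus a finite union of cosets of the projection of $S$. This makes it discrete, contrary to irreducibility.

An infinite finitely generated linear group has an element of infinite order. Hence at most two points of $\mathbb H\cup\partial\mathbb H$ have a finite $\Gamma_v$-orbit. They form an $H$-invariant set, which is empty because the projection of $H$ is dense. ∎

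We refer to the two alternatives as the *bounded case* and the *unbounded case*. Let $\partial^2$ denote ordered pairs of distinct boundary points. Put
$$\mathcal F=\partial^2\mathbb H\times\partial^2T\ \text{ in the unbounded case},\qquad \mathcal F=\partial^2\mathbb H\ \text{ in the bounded case}.$$
In both cases we call the elements of $\mathcal F$ *flats*. We write a flat as $F=(F^-,F^+)$, where $F^-$ consists of its backward endpoints and $F^+$ of its forward endpoints. In the bounded case the distance from a vertex to a flat is measured in $\mathbb H$.

**The flat of a line.** A *line* is a bi-infinite path $(v_n)$ in $\widetilde M$. Let $v\in\Gamma V$ lie over a state $s$ of a component $C$. Restrict the Parry measure of $C$ to the paths which are at $s$ at time $0$, and lift it to a measure $m_v$ on lines with $v_0=v$. After normalization, the past and the future of such a line are independent.

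We use the following theorem, due to Furstenberg for $Y=\mathbb H$ (see [1, Chapter II]) and to Cartwright and Soardi for $Y=T$ [3].

> Let $h_1,h_2,\dots$ be independent identically distributed isometries of $Y$. Suppose that their support generates a group with unbounded orbits in $Y$ and no finite orbit in $\partial Y$. Then for $y\in Y$ the sequence $h_1\cdots h_ny$ converges almost surely to a point of $\partial Y$.

The law of the limit has no atoms, since the atoms of maximal mass would form a finite invariant set.

By Lemma 3.1 the theorem applies to the successive returns of a random line to any given state of $C$, in both time directions. The limits for different states agree, because visits to two given states occur within a bounded time of each other infinitely often. So almost every line converges in both directions, in $\mathbb H$ and, in the unbounded case, also in $T$. Its two limits in each factor are distinct, being independent and without atoms.

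Thus almost every line has a flat. Let $\nu_v$ be the image of $m_v$ on $\mathcal F$. Then
$$\nu_{gv}=g\nu_v,\qquad \nu_v\ \text{is a product of a measure in }F^-\text{ and a measure in }F^+. \tag{3}$$

**Lemma 3.2.** *If $v,v'\in V$ are parallel, then $\nu_v$ and $\nu_{v'}$ are not mutually singular.*

*Proof.* Take a band and a tuple having $v$ and $v'$ among its heavy coordinates. Restrict the Parry measure of the band to the paths through the corresponding vertex at time $0$, and lift these paths through the tuple. By Lemma 1.2(b), the two coordinates give lines with laws dominated by $m_v$ and $m_{v'}$. The two lines stay a bounded distance apart, so they have the same flat. The law of this flat is nonzero and is dominated by both $\nu_v$ and $\nu_{v'}$. ∎

The next lemma follows the entropy method of Kaimanovich [11].

**Lemma 3.3.** *For $m_v$-almost every line, the edges $e_1$ leaving $v$ and $e_0$ entering $v$ are determined by the flat of the line.*

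*Proof.* Choose a path in $C$ by the Parry measure, with state $s_0$ at time $0$, and lift it through $v_0=(1,s_0)$. Write $\mathsf H$ for Shannon entropy, and put $\mathsf h=\mathsf H(e_1\mid s_0,F^+)$.

The vertex $v_j$ and the endpoint $F^-$ are functions of the path up to time $j$. Given $v_j$, the pair $(e_{j+1},F^+)$ is independent of that part of the path. Hence $\mathsf H(e_{j+1}\mid s_0,e_1,\dots,e_j,F)=\mathsf h$ for all $j\ge0$. Summing, and using (U), we get
$$n\mathsf h=\mathsf H(e_1,\dots,e_n\mid s_0,F)=\mathsf H(v_n\mid s_0,F).$$

By stationarity the law of $d(v_n,F)$ does not depend on $n$. Given $\varepsilon>0$, choose $r$ so that $d(v_n,F)\le r$ with probability at least $1-\varepsilon$. On this event there are at most $b_rn^2$ possibilities for $v_n$, with $b_r$ depending only on $r$. (In the bounded case, recall that $\widetilde C_{v_0}$ has bounded projection to $T$.) In any event there are at most $E^n$ possibilities, where $E$ is the number of edges of $M$. So
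$$n\mathsf h\le\log2+\log(b_rn^2)+\varepsilon n\log E .$$
It follows that $\mathsf h=0$. Reversing time gives the claim for $e_0$. ∎

**Proposition 3.4.** *Let $v\in V$ and let $c$ be a $\Gamma_v$-invariant Radon measure on $\mathcal F$. Suppose that $c$ is not singular to $\nu_w$ for some $w\in\widetilde C_v$. Then there are a constant $\kappa>0$ and Borel sets $Y_w\subset\mathcal F$ such that*
$$\nu_w=\kappa\,1_{Y_w}\,c\qquad\text{for all }w\in\widetilde C_v .$$

*Proof.* Let $\rho_w$ be the density of $\nu_w$ with respect to $c$, with value $\infty$ on the singular part. It is defined and positive $\nu_w$-almost everywhere.

For an edge $e$ of $\widetilde C_v$ from $w$ to $w'$, let $\nu_e$ be the image on $\mathcal F$ of the measure on the lines which use $e$. By stationarity this is the same whether computed from $m_w$ or from $m_{w'}$. By Lemma 3.3, $\nu_e$ is the restriction of $\nu_w$ to a Borel set, and also the restriction of $\nu_{w'}$ to a Borel set. Hence $\rho_w=\rho_{w'}$ holds $\nu_e$-almost everywhere.

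So $\rho_{v_0}(F)$ is a shift-invariant function of the line. It is also $\Gamma_v$-invariant, so it descends to the bi-infinite paths in $C$. By ergodicity it is a constant $\kappa$, and the hypothesis makes $\kappa$ finite. ∎

## 4 Invariant currents and the proof of Theorem 1

**Currents.** Identify $PSL_2(\mathbb R)$ with the space of parametrized geodesics of $\mathbb H$. Let $\mathcal GT$ be the space of geodesics $\mathbb Z\to T$. In the unbounded case the space of parametrized flats is $\mathcal P=PSL_2(\mathbb R)\times\mathcal GT$. The group $\mathbb R\times\mathbb Z$ acts on $\mathcal P$ by reparametrization, with quotient $\mathcal F$, and $\Gamma\backslash\mathcal P$ is compact.

An invariant probability measure on $\Gamma\backslash\mathcal P$ lifts to a measure on $\mathcal P$ which is locally the product of Haar measure on $\mathbb R\times\mathbb Z$ and a $\Gamma$-invariant Radon measure on $\mathcal F$. We call the latter its *current*.

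**Lemma 4.1.** *In the unbounded case there is an invariant probability measure $\lambda$ on $\Gamma\backslash\mathcal P$ whose current $c$ is not singular to $\nu_v$ for some $v\in V$. In the bounded case, for each $v\in V$ there is a measure $c$ satisfying the hypothesis of Proposition 3.4.*

*Proof.* Consider the unbounded case. Let $C$ be a component over which $V$ has vertices. Choose a random line over $C$, and let $F$ be its flat. Take the Haar measure on those parametrizations of $F$ whose origin is within $r$ of $v_0$, push it to $\Gamma\backslash\mathcal P$, and take the expectation. This gives a finite measure $\mu_C$. Fix $r$ so large that all the $\mu_C$ are nonzero.

Take a band given by Proposition 2.3, choose a path in it by the Parry measure, and lift this path. Keep the $k\ge\delta R^2$ heavy coordinates given by the proposition. We obtain $k$ lines with a common flat $F$. By Lemma 1.2, modulo $\Gamma$ the $i$-th line has the Parry law of its component $C_i$, and the vertices of the $k$ lines at time $0$ are distinct.

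Project the first of these vertices to $F$. Consider the parametrizations of $F$ whose origin lies in the square of side $2(K_1R+r)$ centered at this projection. Let $\lambda_R$ be the expected image in $\Gamma\backslash\mathcal P$ of the normalized Haar measure on them.

The square contains every point of $F$ within $r$ of one of the $k$ vertices. Since the vertices are distinct, each point is within $r$ of a bounded number of them. Hence
$$\mu_{C_1}+\dots+\mu_{C_k}\le bR^2\lambda_R ,$$
with $b$ independent of $R$. There are finitely many components, so for one of them we have $\mu_C\le b'\lambda_R$ for arbitrarily large $R$, with $b'$ independent of $R$.

Let $\lambda$ be a weak limit of these $\lambda_R$. It is invariant, because the squares form a Følner sequence, and $\mu_C\le b'\lambda$. If its current were singular to $\nu_v$ for all $v$ over $C$, some $\Gamma$-invariant $c$-null set would carry all these $\nu_v$. Then $\mu_C$ would be singular to $\lambda$, a contradiction. Every vertex over $C$ has a translate in $V$, so the first claim follows.

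In the bounded case $\Gamma_v$ lies in the stabilizer $S$ of a point of $T$. Repeat the argument on the compact space $S\backslash PSL_2(\mathbb R)$. In place of the $k$ vertices use $R$ consecutive vertices of one random line in $\widetilde C_v$, and in place of the square use a segment of length $2(KR+r)$. These vertices are distinct by (U), and they have bounded projection to $T$. So each point of $\mathbb H$ is within $r$ of a bounded number of them, and we again get $\mu_C\le b'\lambda_R$. The current of a limit is $S$-invariant and is not singular to some $\nu_w$ with $w\in\widetilde C_v$. ∎

**Rays of measures.** Let $\mathcal M$ be the space of nonzero Radon measures on $\partial^2\mathbb H$, with the vague topology, modulo positive scalars. It is Hausdorff and second countable, and $PSL_2(\mathbb R)$ acts on it continuously.

**Proposition 4.2.** *There is an $H$-invariant point $\Phi\in\mathcal M$ such that the restriction of a measure in $\Phi$ to some Borel set is a nonzero product measure on $\partial\mathbb H\times\partial\mathbb H$.*

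*Proof in the bounded case.* For $v\in V$ put $c_v=\sup\{\nu_w:w\in\widetilde C_v\}$. By Lemma 4.1 and Proposition 3.4 this is a $\Gamma_v$-invariant Radon measure, and $\nu_v$ is its restriction to $Y_v$. By (3) this restriction is a product, and $c_{hv}=hc_v$.

The measure $c_v$ is ergodic for every subgroup $\Lambda$ of finite index in $\Gamma_v$. Indeed, $\Lambda\backslash\widetilde C_v$ is a finite connected covering of $C$, hence is strongly connected, and the Markov chain lifted to it is ergodic. A $\Lambda$-invariant set of flats defines a shift-invariant event for this chain. So it is null for all $\nu_w$ or conull for all $\nu_w$.

If $v,v'$ are parallel, then $c_v$ and $c_{v'}$ are both invariant and ergodic for $\Gamma_v\cap\Gamma_{v'}$. By Lemma 3.2 they are not mutually singular, so they are proportional. Hence the ray $\Phi$ of $c_v$ does not depend on $v\in V$, and $H$ fixes it.

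*Proof in the unbounded case.* Take $\lambda$ and $c$ from Lemma 4.1. By Proposition 3.4 and Lemma 3.2, the relation $\nu_v=\kappa_v1_{Y_v}c$ propagates from one vertex to all $v\in V$.

Disintegrate $c$ over $\partial^2T$ as $c=\int c_\eta\,d\theta(\eta)$, where the $c_\eta$ are nonzero Radon measures on $\partial^2\mathbb H$. Let $\Phi(\eta)\in\mathcal M$ be the ray of $c_\eta$. By the uniqueness of disintegration, $\Phi$ is $\Gamma$-equivariant on a $\Gamma$-invariant conull Borel set $\Omega\subset\partial^2T$. We show that it is constant on the flats charged by $\nu_v$. The argument is of Hopf type, as in the product lemma of Einsiedler and Katok [5].

For $p=(x,\gamma)\in\mathcal P$ such that the pair of ends $\eta$ of $\gamma$ lies in $\Omega$, put
$$f(p)=x^{-1}\Phi(\eta).$$
This function descends to $\Gamma\backslash\mathcal P$ and is invariant under the shift $\sigma$ of $\gamma$. For $y\in PSL_2(\mathbb R)$ write $py=(xy,\gamma)$. Then $f(py)=y^{-1}f(p)$.

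By Lusin's theorem there are compact sets $L_1\subset L_2\subset\cdots$ in the domain of $f$, on each of which $f$ is continuous, with $\lambda(L_i)\to1$. By Birkhoff's theorem, for almost every $p$ there is $i$ such that the forward and the backward $\sigma$-orbits of $p$ each visit $L_i$ with frequency greater than $1/2$. Call a flat *typical* if it has such a parametrization. Then $c$-almost every flat is typical.

Suppose that two typical flats have the same forward end in $T$. Choose parametrizations $p=(x,\gamma)$ and $p'=(xy,\gamma')$ as above. After applying a power of $\sigma$ to one of them, $\gamma$ and $\gamma'$ agree at all large times. For some $i$ there are times $j\to\infty$ at which both $\sigma^jp$ and $\sigma^jp'$ lie in $L_i$. Along a subsequence $\sigma^jp\to p_\infty$, and then $\sigma^jp'\to p_\infty y$. Both limits lie in $L_i$. Therefore
$$f(p')=f(p_\infty y)=y^{-1}f(p_\infty)=y^{-1}f(p).$$
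This says that $\Phi$ takes the same value on the two flats. The same holds for typical flats with the same backward end in $T$.

Now $\nu_v$-almost every flat is typical, and $\nu_v$ is a product by (3). So for almost every pair of flats $F_1,F_2$, the flat $(F_1^-,F_2^+)$ is typical too. It shares an end in $T$ with each of them. Thus $\Phi$ has a constant value $\Phi_v$ on $\nu_v$-almost all flats.

The measures $\nu_v$ and $\nu_{v'}$ are not mutually singular when $v,v'$ are parallel, or are joined by an edge of $\widetilde C_v$. So $\Phi_v$ does not depend on $v\in V$. Since $\Phi_{hv}=h\Phi_v$, it is fixed by $H$.

Finally, condition $\nu_v$ on the pair $\eta$ of ends in $T$. By (3), for almost every $\eta$ the conditional measure is a product of a measure in the backward endpoint and a measure in the forward endpoint. Since $\nu_v=\kappa_v1_{Y_v}c$, it is also a multiple of the restriction of $c_\eta$ to a Borel set, and $c_\eta$ lies on the ray $\Phi_v$. ∎

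**Proof of Theorem 1.** Let $\Phi$ be as in Proposition 4.2. Its stabilizer in $PSL_2(\mathbb R)$ is closed and contains the dense projection of $H$, so it is the whole group. As $PSL_2(\mathbb R)$ is perfect, it fixes each measure on the ray $\Phi$. These measures are therefore multiples of the Liouville measure
$$|\xi-\xi'|^{-2}\,d\xi\,d\xi'$$
on pairs of points of the unit circle.

So a restriction of the Liouville measure is a nonzero product measure. Its two factors have densities $\phi$ and $\psi$, and
$$\phi(\xi)\,\psi(\xi')=|\xi-\xi'|^{-2}\quad\text{almost everywhere on }\{\phi>0\}\times\{\psi>0\}.$$
It follows that
$$|\xi_1-\xi_1'|^2\,|\xi_2-\xi_2'|^2=|\xi_1-\xi_2'|^2\,|\xi_2-\xi_1'|^2$$
on a set of quadruples of positive measure. This is impossible, since the two sides are distinct real analytic functions on the four-dimensional torus. Hence $\Gamma$ is not automatic. ∎

## 5 Consequences, examples and remarks

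**Is irreducibility needed in Theorem 1?**

It is, and it is the only obstruction.

**Corollary 5.1.** *For a cocompact lattice $\Gamma<PSL_2(\mathbb R)\times\mathrm{Aut}(T)$ the following are equivalent:*

(1) *$\Gamma$ is automatic;*

(2) *its projection to $PSL_2(\mathbb R)$ is discrete;*

(3) *$\Gamma$ is virtually a direct product of two hyperbolic groups.*

*Proof.* Theorem 1 shows that (1) implies (2). Hyperbolic groups are automatic, and automaticity passes to direct products and finite extensions [6]. So (3) implies (1).

Assume (2). Let $\Gamma_0$ be the kernel of the projection and $S$ the stabilizer of a vertex $o_2$. The image of $S$ has finite index in the image of $\Gamma$, so $\Gamma_0S$ has finite index in $\Gamma$. Thus $\Gamma_0$ acts cocompactly on $T$. It also acts properly, so it has a finitely generated free subgroup $\Gamma_1$ of finite index.

For large $r$, the elements of $\Gamma_0$ moving $o_2$ by at most $r$ form a finite generating set, which $S$ permutes by conjugation. Hence a subgroup $S_1$ of finite index in $S$ centralizes $\Gamma_0$. The group $S_1\cap\Gamma_1$ is finite, hence trivial. So $S_1\times\Gamma_1$ has finite index in $\Gamma$. ∎

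**The group of Hughes and Valiunas**

The group constructed in [9] is a torsion-free irreducible cocompact lattice acting on the product of $\mathbb H$ and the $24$-regular tree. It is CAT(0), hierarchically hyperbolic, injective and asynchronously automatic [10, Theorem 1.3]. Theorem 1 answers Question 1.1 of [9].

**Corollary 5.2.** *The group of Hughes and Valiunas is not automatic. In particular a torsion-free CAT(0) group can be hierarchically hyperbolic and asynchronously automatic without being automatic.*

This group acts geometrically on the same space as the product of a surface group and a free group of rank $12$, and that product is automatic. So automaticity is not a quasi-isometry invariant even among groups with all the properties just listed.

The example also shows that "automatic" cannot be replaced by "asynchronously automatic" in Theorem 1. Equal speeds are what makes the Parry measures match in Lemma 1.2(b).

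**Commensurating HNN extensions**

Let $S<PSL_2(\mathbb R)$ be a cocompact Fuchsian group and let $t$ commensurate $S$ without normalizing it. The subgroups $S\cap t^{-1}St$ and $tSt^{-1}\cap S$ have the same covolume, hence the same index $m\ge2$ in $S$. Let $\Gamma$ be the HNN extension of $S$ which identifies them through conjugation by $t$. It acts on $\mathbb H$ through $\langle S,t\rangle$, and on its $2m$-regular Bass–Serre tree. These actions make it a cocompact lattice as above. Thus:

**Corollary 5.3.** *This HNN extension is automatic if and only if $\langle S,t\rangle$ is discrete in $PSL_2(\mathbb R)$.*

**Arithmetic examples**

Take a quaternion division algebra over $\mathbb Q$ which splits at $\infty$ and at a prime $p$. The elements of norm one in a $\mathbb Z[1/p]$-order, modulo $\pm1$, form an irreducible cocompact lattice in $PSL_2(\mathbb R)\times PSL_2(\mathbb Q_p)$. The second factor is cocompact in the automorphism group of the $(p+1)$-regular tree, so Theorem 1 applies.

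**Corollary 5.4.** *These lattices are linear, hence residually finite, CAT(0) groups which are not automatic.*

In particular they are not biautomatic; compare [12, Question 12.4].

**Earlier work**

The problem of whether CAT(0) groups are automatic or biautomatic is recorded in [7]. Leary and Minasyan [12] gave the first CAT(0) groups which are not biautomatic. Their groups act on a Euclidean space times a tree, and are not covered by Theorem 1.

The closest result to ours is that of Hughes and Valiunas [9]. From a biautomatic structure they obtain a rational length function on a surface subgroup, and they use invariance under a dense subgroup of $PSL_2(\mathbb R)$ to compare it with hyperbolic length. Our last step follows the same principle. Their length function depends on fellow travelling under left multiplication, which an automatic structure need not have. Its role is played here by the measures attached to bands.

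Parry measures on the automaton of a hyperbolic group were used earlier by Calegari and Fujiwara [2].
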